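# Ergodic Actions of Universal Quantum Groups on Injective von Neumann Algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the ergodic actions of the universal quantum group $A_u(Q)$ on injective von Neumann algebras, for every positive invertible matrix $Q$ of size $n\ge3$. Up to equivariant Morita equivalence, the non-trivial ones are infinite tensor product actions, quasi-free actions on Cuntz algebras, and one further sequence of actions.

We obtain: (1) the exact list of injective von Neumann algebras on which $A_u(Q)$ acts ergodically, all of which are factors; (2) that the hyperfinite $\mathrm{II}_1$ factor is on this list only for scalar $Q$; (3) that every other factor with an ergodic action of $A_u(Q)$ is full, so that type $\mathrm{III}_0$ never occurs; (4) for $n=2$, a reduction of the classification to that of the ergodic actions of $SO_q(3)$.

## 1. Introduction

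A von Neumann algebra on which a compact group acts ergodically is finite and injective [HLS], and for $SU(2)$ it is even of type I [Wa]. Boca [Bo] showed that spectral subspaces remain finite dimensional for compact quantum groups. Wang [W] then discovered that finiteness of the algebra is lost. His main theorems ([W], 3.6 and 5.1) give two ergodic actions of each $A_u(Q)$, one on a UHF algebra and one on a Cuntz algebra. For suitable $Q$, their weak closures are the injective factors $R$, $R_\lambda$ and $R_\infty$ of types $\mathrm{II}_1$, $\mathrm{III}_\lambda$ and $\mathrm{III}_1$. He asked whether compact quantum groups can act ergodically in type $\mathrm{III}_0$, and whether a compact matrix quantum group of non-Kac type can act ergodically on $R$.

Ergodic actions have since been described by module categories [DY1], and those of $SU_q(2)$ by weighted graphs [DY2]. Many ergodic actions of $A_u(Q)$ are constructed in [BDV, PR], but these works do not determine which factors arise. Pinzari [Pi] bounded $\lambda$ from below for actions with factorial centralizer. Krajczok and Sołtan [KS] reached type $\mathrm{III}_0$ with infinite products of quantum groups. The second question, as worded, is settled by letting $A_u(Q)\times A_u(n)$ act on $M_n(\mathbb C)\otimes R$. Neither construction says anything about $A_u(Q)$ itself.

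Our aim is to complete Wang's theorems to a classification. For $n\ge 3$ we find all ergodic actions of $A_u(Q)$ on injective von Neumann algebras (Theorem 5.2) and all the algebras that carry them (Theorem 5.3). Both of Wang's questions have a negative answer for these quantum groups. If the ratios of the eigenvalues of $Q$ generate a dense subgroup of $\mathbb R_+^*$, then $R_\infty$ is the only infinite dimensional injective algebra that occurs. The quantum group $A_u(n)$, on the other hand, acts on an explicit countable family of Powers factors and never on $R_\infty$. For $n=2$ the classification includes all ergodic actions of $SO_q(3)$, which are described by the graphs of [DY2]. We do not compute the types of these.

The main difficulty is to prove non-injectivity when $Q$ is far from scalar. The known criterion for the free orthogonal quantum groups [VV] requires a bound on the norm of the parameter matrix. We use instead an exact computation inside Podleś spheres [Po], based on the spectral analysis of [Ko, KV]. We also rely on Banica's fusion rules [Ba], the linking algebras of [BDV], and Ueda's theorem on free products [Ue].

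The paper is arranged as follows. In §2 we attach a weighted graph to an ergodic action. In §3 we construct three families of actions and compute their types. In §4 we prove the non-injectivity theorem, and in §5 we deduce the classification. In §6 we treat non-injective factors.

## 2. Attaching a weighted graph to an ergodic action

In this section we adapt the graphs of [DY2] to $A_u(Q)$ and study one example in detail.

*Notation.* Let $Q$ be a positive invertible $n\times n$ matrix, $n\ge2$. After conjugating and rescaling, we may assume that
$$Q^{-1}=\operatorname{diag}(r_1,\dots,r_n),\qquad \sum r_i=\sum r_i^{-1}=d=q+q^{-1},\qquad 0<q\le 1 .$$
Then $d\ge n$, and $A_u(Q)$ is defined by the unitarity of $u=(u_{ij})$ and $\bar u=(r_i^{-1/2}u_{ij}^*r_j^{1/2})$. We call $u$ and $\bar u$ *letters*, and put $r_i^u=r_i$ and $r_i^{\bar u}=r_i^{-1}$. Exchanging the letters replaces $Q$ by $Q^{-1}$. Since every $r_j^{\pm1}$ exceeds $1/d$,
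$$r_i^{\pm1}<d-2/d<q^{-1}\qquad\text{if } n\ge3. \tag{2.1}$$

We recall the results of [Ba]. The irreducible representations are labelled by the words $v$ in the two letters. The product $v\otimes v'$ is the sum of the words $v_1v_2$ over all factorizations $v=v_1g$, $v'=\bar g v_2$. Here $\bar g$ is $g$ reversed, with the letters exchanged. In particular, a word is the tensor product of its *blocks*, its maximal alternating subwords.

A *cup* inserts the invariant vector $\sum_i(r_i^\epsilon)^{-1/2}e_i\otimes e_i$ at two adjacent places with letters $\epsilon,\bar\epsilon$. Intertwiners between tensor products of letters are spanned by the maps consisting of adjoints of cups followed by cups. The space $H_v\subset(\mathbb C^n)^{\otimes|v|}$ of $v$ is the orthogonal complement of the ranges of the cups.

Let $Q_v$ be the restriction to $H_v$ of the tensor product of one $Q$ for each $u$ and one $Q^{-1}$ for each $\bar u$. Put $d_v=\operatorname{Tr}Q_v$. For an alternating word of length $k$, this number is $d_k=q^{-k}+q^{-k+2}+\dots+q^k$.

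Actions $\alpha$ on von Neumann algebras are normal and injective. An ergodic action has a unique invariant state, which is faithful, and it has finite dimensional spectral subspaces [Bo].

**Definition 2.1.** Let $v=(v_{ij})$ be a unitary representation. A *$v$-multiplet* is a family $(S_j)$ with $\alpha(S_j)=\sum_iS_i\otimes v_{ij}$. The *amplification* of $M$ by $v$ is $B(H_v)\otimes M$ with the action $\operatorname{Ad}(v_{13})\circ(\mathrm{id}\otimes\alpha)$. Two ergodic actions are *Morita equivalent* if one is the reduction of a finite dimensional amplification of the other by a minimal invariant projection.

Fix an ergodic action on $M$. We use the following form of the duality of [DY1]; see also [DC]. Amplify $M$ by infinitely many copies of every irreducible representation. The fixed point algebra becomes a direct sum of type I factors, indexed by a set $J$. Choose a minimal projection $p_x$ in each of them, and let $L$ be the reduction by $\sum p_x$.

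Every $p_x$ has central support $1$ in $L$. The algebras $M_x=p_xLp_x$ carry the ergodic actions Morita equivalent to the given one, and $M=M_o$ for some $o\in J$. The $v$-multiplets in $p_yLp_x$ form a finite dimensional Hilbert space $K_v(y,x)$, with $\langle S,T\rangle p_y=\sum_iS_iT_i^*$. For fixed $x$, orthonormal bases of the spaces $K_v(y,x)$, $y\in J$, together form a finite family $\{S^e\}$ with $\sum_eS_i^{e*}S^e_j=\delta_{ij}p_x$. Thus multiplication gives
$$K_{v\otimes v'}(z,x)=\bigoplus_yK_v(z,y)\otimes K_{v'}(y,x),$$
and $vx=\sum_y\dim K_v(y,x)\,y$ defines a module over the fusion ring.

The graph $\Gamma$ has vertices $(x,\epsilon)$, where $x\in J$ and $\epsilon$ is a letter. Choose an orthonormal basis of $K_u(y,x)$ that diagonalizes the positive form $\sum_ir_iT_i^*S_i\in\mathbb Cp_x$. Each basis vector $S^e$ is an edge $e$ from $(x,u)$ to $(y,\bar u)$, and its eigenvalue is the *weight* $w_e$. The reversed edge carries the $\bar u$-multiplet $S^{\bar e}_i=(r_i/w_e)^{1/2}S_i^{e*}$ and has weight $1/w_e$.

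For edges $e,f$ leaving $(x,\epsilon)$, with $e$ ending at $(y,\bar\epsilon)$, we have
$$\sum_iS^e_iS_i^{f*}=\delta_{ef}p_y,\qquad \sum_ir_i^\epsilon S_i^{e*}S_i^f=\delta_{ef}w_ep_x,\qquad \sum_eS_i^{e*}S^e_j=\delta_{ij}p_x. \tag{2.2}$$
So the weights leaving a vertex add up to $d$, and every weight is at least $1/d$. The $*$-algebra $L_0$ generated by the $S_i^e$ contains all multiplets in the corners $p_yLp_x$, and is therefore weakly dense in $L$.

Let $\varphi$ be the sum of the invariant states of the $M_x$. For $T\in K_\epsilon(y,x)$, invariance gives
$$\varphi(T_i^*S^e_j)=\delta_{ij}\frac{w_e\langle S^e,T\rangle}{d},\qquad \varphi(S^e_jT_i^*)=\delta_{ij}\frac{\langle S^e,T\rangle}{r_j^\epsilon d}.$$
Other spectral subspaces contribute nothing, so
$$\varphi(aS^e_i)=w_er_i^\epsilon\,\varphi(S_i^ea),\qquad a\in p_xLp_y. \tag{2.3}$$
This determines the modular group.

Let $M_x^\epsilon$ be the von Neumann algebra generated by the monomials in the $S^e_i$ along closed paths at $(x,\epsilon)$, read from right to left. It is the weakly closed span of the $(\bar\epsilon\epsilon)^k$-multiplets in $M_x$, $k\ge0$. We call $(x,\epsilon)$ a *tip* if $M_x^\epsilon=\mathbb C$.

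**Lemma 2.2.**

(1) *The value of $\varphi$ on a monomial along a closed path is determined by $Q$ and the weighted graph. It is unchanged under weight preserving coverings of such graphs.*

(2) *If $M$ is injective, then for every $x$ at least one of $(x,u)$, $(x,\bar u)$ is a tip.*

(3) *A vertex $(x,\epsilon)$ is a tip if and only if its component is a half-line with endpoint $(x,\epsilon)$. In that case, let $v_k$ be the alternating word of length $k$ ending in $\epsilon$, and write $v_{k+1}=\epsilon_kv_k$. Then the $k$-th vertex of the half-line is $(x_k,\epsilon_k)$, where $x_k=v_kx$.*

*Proof.* (1) The monomials along a fixed path define an equivariant map from a tensor product of letters to $M_x$. Its composition with $\varphi$ is determined by its values on invariant vectors, and these are spanned by iterated cups. By (2.2), a cup on two consecutive edges gives $0$ unless the path backtracks there. If it does, the cup deletes both edges and contributes a power of their weight. Coverings preserve this rule.

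(2) Alternating tensor products of words $(\bar uu)^k$ and $(u\bar u)^l$, with $k,l\ge1$, are irreducible and non-trivial. Hence $M_x^u$ and $M_x^{\bar u}$ are free with respect to $\varphi$. By (2.3), their free product is the range of a conditional expectation of $M_x$. If neither is $\mathbb C$, both have dimension at least $4$. The free product then has a direct summand that is a diffuse full factor ([Ue], Theorem 4.1), and so it is not injective.

(3) For $k\equiv l \pmod 2$, the product $\bar v_l\otimes v_k$ is the sum of the $v_j$ with $j$ even and $|k-l|\le j\le k+l$. At a tip this gives
$$\sum_y\dim K_{v_k}(y,x)\dim K_{v_l}(y,x)=\delta_{kl}.$$
So each $v_kx$ is a single point $x_k$, and the vertices $(x_k,\epsilon_k)$ are distinct. The rule $\epsilon_k\otimes v_k=v_{k+1}\oplus v_{k-1}$ shows that they form a half-line. Conversely, on a half-line the same rule gives $v_kx=x_k$ by induction. Hence $K_{v_{2k}}(x,x)=0$ for $k\ge1$. Q.E.D.

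*An Example.* Let $Q_2=\operatorname{diag}(q,q^{-1})$. By [BDV], §6, there is a von Neumann algebra $\mathcal E$ generated by two $u$-multiplets $Z^+,Z^-$ that satisfy (2.2) with weights $q,q^{-1}$. It carries commuting ergodic actions of $A_u(Q)$ and $A_u(Q_2)$ with the same invariant state. The second action is on the index $\pm$.

For the action of $A_u(Q)$, the set $J$ is a point and $\Gamma$ is a cycle of length two. Write $Z^{\epsilon,\pm}$ for the $\epsilon$-multiplet of weight $q^{\pm1}$. The torus of $A_u(Q_2)$ gives a circle action in which $Z^{\epsilon,\pm}$ has *degree* $\pm1$.

**Lemma 2.3.** *Let $n\ge3$, let $I$ be a non-empty proper subset of $\{1,\dots,n\}$, and let $s=\sum_Ir_i$. Put*
$$a=q^{-1}\sum_Ir_iZ_i^{+*}Z_i^+,\quad b=\sum_Ir_iZ_i^{+*}Z_i^-,\quad c=q\sum_Ir_iZ_i^{-*}Z_i^-,\quad t=t_I=a+c-1,$$
*and put $\kappa=q^{-1}-q$, $\mu_+=s-q$, $\mu_-=q^{-1}-s$. Then $\kappa a=\mu_-+q^{-1}t$ and $\kappa c=\mu_+-qt$. The elements $t,b$ generate $B(\ell^2)\oplus B(\ell^2)$, on which $\varphi=\operatorname{Tr}(|t|\,\cdot)$. On the summand with sign $\pm$,*
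$$tf_k=\pm\mu_\pm q^{2k+1}f_k,\qquad \kappa bf_k=\sqrt{\mu_\pm(1-q^{2k+2})(\mu_\mp+\mu_\pm q^{2k+2})}\,f_{k+1}\qquad(k\ge0).$$

*Proof.* By (2.1), $\mu_\pm>0$. By (2.2), $qa+q^{-1}c=s$, which gives the formulas for $a$ and $c$. Let $U$ be the unitary $2\times n$ matrix with rows $Z^{\bar u,-}$ and $Z^{\bar u,+}$. Then $\begin{pmatrix}a&b\\b^*&c\end{pmatrix}=U1_IU^*$ is a projection. This yields the relations of a Podleś sphere:
$$tb=q^2bt,\quad \kappa^2b^*b=(\mu_+-qt)(\mu_-+qt),\quad \kappa^2bb^*=(\mu_+-q^{-1}t)(\mu_-+q^{-1}t).$$

Thus $-q\mu_-\le t\le q\mu_+$. The polar part of $b$ is an isometry, whose defect projection is the spectral projection of $t$ at the two endpoints. Its Wold decomposition consists of multiples of the two stated representations and a part where $t=0$.

By (2.3), $t$ lies in the centralizer and $\varphi(yb)=q^{-2}\varphi(by)$ for all $y$. So the kernel of $t$ has mass zero, and $\varphi$ is a multiple of $\operatorname{Tr}(|t|\,\cdot)$ on each summand. The two multiples are determined by $\varphi(1)=1$ and $\varphi(t)=2s/d-1$. Both equal $1$, because $\operatorname{Tr}|t|=1$ and $\operatorname{Tr}(t|t|)=2s/d-1$. Q.E.D.

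## 3. Ergodic actions on infinite tensor products, Cuntz algebras and boundary algebras

We now construct the actions that appear in the classification. The first two families extend those of [W], which use only the letter $u$.

*Product actions.* Take an infinite word with infinitely many blocks $\beta_1,\beta_2,\dots$. The representations $\beta_1\otimes\dots\otimes\beta_j$ are irreducible. By [W], 2.5, 3.4 and 3.5, their adjoint actions define an ergodic action on the von Neumann algebra
$$\bigotimes_j\big(B(H_{\beta_j}),\ \operatorname{Tr}(Q_{\beta_j}\cdot)/d_{\beta_j}\big).$$

*Cuntz actions.* Take a non-empty word $v$ whose first and last letters agree. Its tensor powers are irreducible and pairwise inequivalent. Let the generators of $\mathcal O_{\dim H_v}$ transform as a $v$-multiplet. The proof of [W], 5.1, shows that this action is ergodic and preserves the quasi-free state with density $Q_v/d_v$. We pass to the weak closure.

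*Boundary actions.* For $k\ge0$, let $B_k\subset\mathcal E^u$ be generated by the monomials whose degree is a multiple of $2k$. It is invariant under $A_u(Q)$. The algebra $B_0$ is the counterpart of the Poisson boundary in [VV], and $B_1=\mathcal E^u$ is a counterpart of the Cuntz–Pimsner algebras in [HN].

All these algebras are injective. For the first two families this is standard. On $B_1$, the ergodic action of $A_u(Q_2)$ factors through its projective version, which is $SO_q(3)$ [Ba]. Ergodic actions of $SO_q(3)$ are on nuclear $C^*$-algebras [Bo], so $B_1$ is injective. Each $B_k$ is the fixed point algebra of a compact group acting on $B_1$.

*Notation.* Let $\Lambda_Q\subset\mathbb R_+^*$ be generated by the ratios $r_i/r_j$. For $\rho>0$, let $R(Q,\rho)$ be $R$, $R_\lambda$ or $R_\infty$, according as the closed group generated by $\Lambda_Q$ and $\rho$ is $\{1\}$, $\lambda^{\mathbb Z}$ or $\mathbb R_+^*$. These factors are characterized by injectivity and type [C3, Ha]. Let $\deg v$ be the number of letters $u$ in $v$ minus the number of letters $\bar u$.

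**Theorem 3.1.** *Let $n\ge3$.*

(1) *Every product action is an action on $R(Q,1)$.*

(2) *The Cuntz action of $v$ is an action on $R(Q,r_1^{\deg v}d_v)$.*

(3) *$B_k\cong R(Q,q^{2k})$ for all $k\ge0$.*

*Proof.* (1) The case of scalar $Q$ is clear. In general the modular spectrum lies in the closure of $\Lambda_Q$. So it suffices to show that each $r_i/r_j$ lies in the asymptotic ratio set [AW, C1].

Fix a third index $l$. Let $\beta$ be a block of length $k\ge3$, and let $\beta''$ and $\beta'''$ be $\beta$ without its first two and first three letters. Let $Y$ consist of the vectors of $H_{\beta''}$ orthogonal to $e_l\otimes H_{\beta'''}$. The spaces $e_i\otimes e_l\otimes Y$ and $e_j\otimes e_l\otimes Y$ are orthogonal to all cups, so they lie in $H_\beta$. The eigenvalues of $Q_\beta$ on them differ by the factor $(r_i/r_j)^{\pm1}$.

The space $Y$ is the kernel of a map to $e_l\otimes H_{\beta'''}$ that intertwines the $Q$-operators. By (2.1) and $d_{k-2}\ge q^{-1}d_{k-3}$,
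$$\operatorname{Tr}(Q_{\beta''}|_Y)\ge d_{k-2}-(d-2/d)d_{k-3}\ge(2/d-q)d_{k-3}.$$
As $d_k\le d^3d_{k-3}$, the masses of both spaces are bounded below independently of $\beta$. For $k\le2$, use the vectors $e_i,e_j$ or $e_i\otimes e_l,\ e_j\otimes e_l$. The sum of these masses over all blocks diverges, as required.

(2) The type is given by the closed group generated by the eigenvalues of $Q_v/d_v$ ([Iz], Theorem 4.7). These eigenvalues lie in $r_1^{-\deg v}d_v^{-1}\Lambda_Q$. By the proof of (1), their ratios generate $\Lambda_Q$.

(3) We first show that the centralizer $C$ of $\varphi$ in $B_k$ is a factor.

Put $\epsilon_m=u$ for even $m$ and $\epsilon_m=\bar u$ for odd $m$. Let $\mathcal V$ be the set of pairs $(m,\nu)$ with $\nu\in\Lambda_Q$ for even $m$ and $\nu\in r_1\Lambda_Q$ for odd $m$. Call a bounded family $(z_{m,\nu})_{(m,\nu)\in\mathcal V}$ *central* if each $z_{m,\nu}$ lies in the centralizer of $\mathcal E^{\epsilon_m}$ and
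$$Z_i^{\epsilon,\pm}z_{m,\nu}=z_{m\pm1,\,\nu r_i^\epsilon}\,Z_i^{\epsilon,\pm},\qquad\epsilon=\epsilon_m. \tag{3.1}$$
Central families form a $*$-algebra.

Every element of the centre of $C$ is the entry $z_{0,1}$ of a central family. To see this, let $\mathcal V'$ be the image of $\mathcal V$ under $(m,\nu)\mapsto(m\bmod 2k,\ q^m\nu)$. Consider the von Neumann subalgebra of $\mathcal E\,\bar\otimes\,B(\ell^2\mathcal V')$ generated by the $Z_i^{\epsilon_m,\pm}$, each tensored with the matrix unit of its step in (3.1). By (2.3), its corner at $(0,1)$ is $C$. The centre of a corner is the corner of the centre, which proves the claim.

It remains to show that central families are constant scalars. We may assume that all entries have the same degree.

*Degree zero.* Put $f(m,\nu)=\varphi(z_{m,\nu})$ and $\epsilon=\epsilon_m$. Evaluate
$$\sum_{i,\pm}q^{\pm1}\varphi\big(z_{m\pm1,\nu}Z_i^{\epsilon,\pm}(Z_i^{\epsilon,\pm})^*\big)$$
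once directly, and once using (3.1) and (2.3). By (2.2), this gives
$$qf(m+1,\nu)+q^{-1}f(m-1,\nu)=\sum_i(r_i^\epsilon)^{-1}f(m,\nu/r_i^\epsilon). \tag{3.2}$$
Applying (3.2) twice gives a convolution equation on $2\mathbb Z\times\Lambda_Q$. A character $(\zeta,\theta)$ satisfies it only if
$$q^2\zeta+q^{-2}\zeta^{-1}=n-2+\sum_{i<j}(\xi_{ij}+\xi_{ij}^{-1}),\qquad \xi_{ij}=\frac{r_i}{r_j}\,\theta\Big(\frac{r_i}{r_j}\Big).$$

The function $F(X)=\frac12(|X-2|+|X+2|)$ satisfies $F(\xi+\xi^{-1})=|\xi|+|\xi|^{-1}$ and $F(X+Y)\le F(X)+|Y|$. Therefore
$$d^2-2\le\frac{r_1}{r_2}+\frac{r_2}{r_1}+\Big|n-2+\sum_{i<j,\ (i,j)\ne(1,2)}(\xi_{ij}+\xi_{ij}^{-1})\Big|\le d^2-2 .$$
Since $n-2>0$, equality forces $\theta(r_i/r_j)=1$ for all $(i,j)\ne(1,2)$. Hence $\theta=1$, and then $\zeta=1$. A bounded function whose spectrum is the trivial character is constant, by Wiener's theorem. So $f$ is constant for even $m$. By (3.2) and boundedness, it takes the same value for odd $m$. Subtracting this constant, we may assume that $f=0$.

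We show by induction on $j$ that $\varphi(z_{m,\nu}y)=0$ for all $(m,\nu)$ and all monomials $y\in\mathcal E^{\epsilon_m}$ of length $2j$. Only monomials of degree zero matter. By the last relation in (2.2),
$$Z_i^{\bar\epsilon,+}Z_{i'}^{\epsilon,-}\equiv-q\,Z_i^{\bar\epsilon,-}Z_{i'}^{\epsilon,+}\quad\text{modulo scalars}.$$
So we may assume that $y$ consists of $j$ factors with sign $-$, followed by $j$ factors with sign $+$.

Move the first factor, say $Z_i^{\epsilon,-}$, to the end by (3.1) and (2.3). Then move its sign back through the $j$ plus signs. This rotates the indices of $y$, changes $(m,\nu)$, and produces the factor $(-1)^jq^{j+1}/r_i^\epsilon$. After $2j$ such steps we are back at $y$. The product of the numbers $r_i^\epsilon$ that have appeared is the modular eigenvalue of $y$. If it differs from $1$, then $\varphi(z_{m,\nu}y)=0$ already. Otherwise
$$\sup_{m,\nu}|\varphi(z_{m,\nu}y)|\le q^{2j(j+1)}\sup_{m,\nu}|\varphi(z_{m,\nu}y)|,$$
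where the suprema are over $m$ of the given parity. This completes the induction, and so $z=0$.

*Non-zero degree.* Suppose that $z\ne0$. By the degree zero case, $z^*z$ and $zz^*$ are scalars, so we may take the entries of $z$ to be unitary. If $z'$ is a translate of $z$ by $2\mathbb Z\times\Lambda_Q$, then $z^*z'$ is also a scalar. Hence, up to phases, $z_{m,\nu}$ is a unitary $z^{\epsilon_m}$ depending only on the parity of $m$.

The map $u_{ij}\mapsto\delta_{ij}g_i$ grades $\mathcal E$ by the free group on $g_1,\dots,g_n$, and preserves $\varphi$. Let $z_g^\epsilon$ be the Fourier components of $z^\epsilon$. Then $\rho_\epsilon(g)=\varphi(|z_g^\epsilon|^2)$ is a probability distribution on the free group. Taking components in (3.1), for $z$ and $z^*$, gives
$$Z_i^\pm|z_g^u|^2=|z^{\bar u}_{g_igg_i^{-1}}|^2Z_i^\pm .$$
The computation leading to (3.2) now yields
$$d\rho_{\bar u}(g)=\sum_ir_i^{-1}\rho_u(g_i^{-1}gg_i),\qquad d\rho_u(g)=\sum_ir_i\,\rho_{\bar u}(g_igg_i^{-1}).$$

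So the finite set where $\rho_u$ is maximal is invariant under conjugation by all $g_j^{-1}g_i$. These elements generate a non-abelian free group, since $n\ge3$. The set therefore consists of the identity $e$ alone, and $z_e^u\ne0$. But $z_e^u$ is fixed by the diagonal torus and has non-zero degree. By (2.3) it cannot lie in the centralizer, whereas all components of $z^u$ do. This is a contradiction.

Thus $C$ is a factor. So $B_k$ is a factor, and its $S$-invariant is the modular spectrum [C1]. All modular eigenvalues lie in the group generated by $\Lambda_Q$ and $q^{2k}$, and we check that the generators occur.

By Lemma 2.3, $b^k\in B_k$ is non-zero, which gives $q^{2k}$. The elements $Z_i^{+*}Z_j^+$ span a quotient of $\bar u\otimes u=1\oplus\bar uu$ that contains the non-scalar element $a$. So they are all non-zero, which gives the $r_i/r_j$. Finally, $B_k$ is infinite dimensional because it contains $t$. Q.E.D.

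## 4. Non-injectivity of the algebras generated by a covariant projection

This section supplies the obstruction that rules out almost all weighted graphs.

Consider an ergodic action on $M$. A projection $P\in M_n(M)$ is *covariant of weight $w$* if
$$\alpha(P_{ij})=\sum_{k,l}P_{kl}\otimes u_{ki}^*u_{lj},\qquad\sum_ir_iP_{ii}=w .$$

**Lemma 4.1.** *The von Neumann algebra $N(Q,w)$ generated by the $P_{ij}$, together with its state $\varphi$, depends only on $Q$ and $w$. The $P_{ii}$ lie in the centralizer of $\varphi|_{N(Q,w)}$.*

*Proof.* The monomials of length $k$ define an equivariant map on $(\bar u\otimes u)^{\otimes k}$. Composing it with a cup gives a real multiple of the corresponding map for $k-1$, by $P^2=P$ or by $\sum r_iP_{ii}=w$. As in Lemma 2.2(1), the moments are therefore real and depend only on $Q$ and $w$.

For the same reason, the components of types $1$ and $\bar uu$ of a monomial $y$ lie in the span of $1$ and the $P_{kl}$. Only these components contribute to $\varphi(P_{ii}y)$ and $\varphi(yP_{ii})$. By invariance under the diagonal torus, we need only consider $y=P_{kk}$. The number $\varphi(P_{ii}P_{kk})$ is real, so it equals $\varphi(P_{kk}P_{ii})$. Q.E.D.

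The next lemma is a known fact about Al-Salam–Chihara polynomials (compare [Ko, KV]). We include its short proof.

**Lemma 4.2.** *Let $0<p<1$ and $\gamma<0<\gamma'$. Consider the Jacobi matrix with diagonal entries $(\gamma+\gamma')p^k$ and off-diagonal entries $\sqrt{(1-p^{k+1})(1-\gamma\gamma'p^k)}$, $k\ge0$. Its eigenvalues on $\ell^2$ are simple. They are the numbers $x+x^{-1}$ with $x\in\{\gamma p^j,\gamma'p^j:j\ge0\}$ and $|x|>1$.*

*Proof.* Let $(y_k)$ solve the eigenvalue recursion for $\zeta+\zeta^{-1}$, where $|\zeta|\le1$ and $y_0=1$. Put
$$h(z)=\sum_ky_kz^k\prod_{j<k}\sqrt{\frac{1-\gamma\gamma'p^j}{1-p^{j+1}}} .$$
The products are bounded above and below, so $y\in\ell^2$ if and only if $h\in H^2$. The recursion becomes
$$(1-\zeta z)(1-z/\zeta)h(z)=(1-\gamma z)(1-\gamma'z)h(pz).$$
Hence
$$h(z)=\prod_{j\ge0}\frac{(1-\gamma p^jz)(1-\gamma'p^jz)}{(1-\zeta p^jz)(1-p^jz/\zeta)} .$$
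This function is in $H^2$ exactly when it has no pole in the closed disc. The zeros of the numerator are real and simple. So the condition is that $|\zeta|<1$ and that $\zeta^{-1}$ is some $\gamma p^j$ or $\gamma'p^j$. Q.E.D.

**Theorem 4.3.** *If $n\ge3$ and $q<w<q^{-1}$, then $N(Q,w)$ is not injective.*

*Proof.* Put $\nu_+=w-q$, $\nu_-=q^{-1}-w$ and $w'=d-w$. In $\mathcal E$, let
$$X=\kappa^{-1/2}(\nu_-^{1/2}Z^++\nu_+^{1/2}Z^-),\qquad Y=\kappa^{-1/2}(-\nu_+^{1/2}Z^++\nu_-^{1/2}Z^-).$$
Then $P_{ij}=X_i^*X_j$ is a covariant projection of weight $w$, and $1-P=(Y_i^*Y_j)$. We realize $N=N(Q,w)$ in this way.

*Reduction to $1\le w\le d/2$.* Passing to $1-P$ shows that $N(Q,w)=N(Q,w')$. The $\bar u$-multiplet $(r_i/w)^{1/2}X_i^*$ shows that the $X_iX_j^*$ generate $N(Q^{-1},1/w)$. The $X_i$ generate a Morita equivalence between this algebra and $N$. So injectivity is preserved by both substitutions.

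Suppose that $w<1$. If $1/w\le d-1$, replace $w$ by $1/w$. Otherwise replace it by $d-1/w$, which lies in $(w,1)$, and repeat. The process stops, because $w\mapsto d-1/w$ has no fixed point in $(q,1]$. We arrive in $[1,d-1]$, and by symmetry in $[1,d/2]$.

Assume now that $N$ is injective. Let $\Phi:\mathcal E\to N$ be a conditional expectation, not necessarily normal, and put $\psi=\varphi\circ\Phi$. Define
$$k(x)=\max(1-x,0)^2,\qquad g(s)=k(sw)+k(sw').$$
We claim that, in the notation of Lemma 2.3,
$$\psi(t_I)=g(d-s)-g(s). \tag{4.1}$$

*Proof of (4.1).* Both sides change sign when $I$ is replaced by its complement. So let $s\le d/2$, in which case $g(d-s)=0$. Consider the element
$$A=\sum_Ir_iP_{ii}\in N .$$
By Lemma 4.1, $\psi$ is invariant under conjugation by $e^{ixA}$, $x\in\mathbb R$. By Lemma 2.3,
$$\kappa^2A=q\mu_-\nu_-+q^{-1}\mu_+\nu_++(\nu_--\nu_+)t+\sqrt{\nu_+\nu_-}\,\kappa(b+b^*).$$
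Thus $A$ lies in $B(\ell^2)\oplus B(\ell^2)$, where $t$ is a Hilbert–Schmidt operator. By the mean ergodic theorem in the Hilbert–Schmidt class, the averages of $e^{ixA}te^{-ixA}$ converge in norm to $\sum_\lambda p_\lambda tp_\lambda$. Here the $p_\lambda$ are the eigenprojections of $A$. Hence
$$\psi(t)=\psi\Big(\sum_\lambda p_\lambda tp_\lambda\Big).$$

Put $\sigma=(\mu_-/\mu_+)^{1/2}$ and $\tau=(\nu_-/\nu_+)^{1/2}$. Since $1\le w\le d/2$, we have $1\le\tau\le q^{-1/2}$. Since $(d-2/d)^{-1}<s\le d/2$ by (2.1), we have $1\le\sigma\le q^{-2}$. The operator
$$\frac{\kappa^2A-q\mu_-\nu_--q^{-1}\mu_+\nu_+}{\sqrt{\mu_+\mu_-\nu_+\nu_-}}$$
is the Jacobi matrix of Lemma 4.2 with $p=q^2$. Its parameters $(\gamma,\gamma')$ are
$$(-q/(\sigma\tau),\ q\tau/\sigma)\ \text{ on the summand }+,\qquad(-q\sigma\tau,\ q\sigma/\tau)\ \text{ on the summand }- .$$

The first two parameters have modulus less than $1$, so the summand $+$ contains no eigenvector. The last two have modulus less than $q^{-2}$, so each gives at most one eigenvalue. Substitution shows that these are the eigenvalues $0$ and $s$ of $A$. They occur exactly when $sw<1$ and $sw'<1$ respectively, because
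$$q^2\mu_-\nu_--\mu_+\nu_+=(1-q^2)(1-sw),\qquad q^2\mu_-\nu_+-\mu_+\nu_-=(1-q^2)(1-sw').$$

For $i\in I$ we have $X_ip_0=0$, and hence $Y_i^*Y_ip_0=p_0$. Expressing $Z^\pm$ through $X$ and $Y$ gives $p_0(a+c)p_0=sw\,p_0$, that is, $p_0tp_0=-(1-sw)p_0$. If $p_0\ne0$, it has rank one and lies in the summand where $t<0$. Therefore
$$\psi(p_0)=\varphi(p_0)=\operatorname{Tr}(|t|p_0)=1-sw .$$
So $\psi(p_0tp_0)=-k(sw)$ in all cases. Similarly $Y_ip_s=0$ for $i\in I$, and $\psi(p_stp_s)=-k(sw')$. This proves (4.1).

*The contradiction.* Partition $\{1,\dots,n\}$ into three non-empty sets $I_1,I_2,I_3$, with sums $s_1\le s_2\le s_3$. By (2.2), $t_{I_1}+t_{I_2}+t_{I_3}=-1$. Since $s_3\ge d/3\ge1$, we have $g(s_3)=0$. So (4.1) gives
$$1=\sum_j\big(g(s_j)-g(d-s_j)\big)\le g(s_1)+g(s_2)-g(s_1+s_2). \tag{4.2}$$

Put $x=s_1w$. If $x\ge1$, the right side of (4.2) is zero, so let $x<1$. From $\sum r_i^{-1}=d$ we get $s_1^{-1}+s_2^{-1}<d$, and hence $s_1>1/d$ and $s_2>2/d$. It follows that $k(s_2w')=0$. It also follows that $1-s_1w'=1-s_1d+x<x$, so $k(s_1w')<x^2$. By convexity,
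$$k(s_2w)-k(s_2w+x)\le k(x)-k(2x).$$
The right side of (4.2) is therefore strictly less than $2k(x)-k(2x)+x^2$. This equals $1-x^2$ for $x\le\frac12$, and $1-(1-x)(3x-1)$ for $\frac12\le x<1$. Both are at most $1$, which contradicts (4.2). Q.E.D.

## 5. Classification of the ergodic actions on injective von Neumann algebras

We first determine the components of $\Gamma$, and then the way they fit together.

**Lemma 5.1.** *Let $n\ge3$ and let $M$ be injective. Then each component of $\Gamma$ is a half-line, a line, or a cycle of even length. In the last two cases the weights are $q$ in one direction and $q^{-1}$ in the other.*

*Proof.* Let $E$ be a set of edges leaving $(x,\epsilon)$. Then $P_{ij}=\sum_{e\in E}S_i^{e*}S^e_j$ is a covariant projection for $Q$ or $Q^{-1}$, of weight $\sum_Ew_e$. By (2.3), the algebra it generates is the range of a conditional expectation of $M_x$, so it is injective. By Theorem 4.3, no such sum of weights lies in $(q,q^{-1})$.

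Since $d\ge3$, we have $2q<q^{-1}$. If all weights at a vertex were at most $q$, some partial sum would lie in $(q,2q]$. So one weight is at least $q^{-1}$, and the others add up to at most $q$. As $q<2/d$ and every weight is at least $1/d$, there is at most one other edge.

Thus all degrees are at most two, and successive weights along a path obey $w\mapsto d-1/w$. Starting from an endpoint, where $w=d$, they stay above $q^{-1}$. They never reach the value $1/d$ of an edge into an endpoint, so finite paths do not occur.

On a line or a cycle, a weight below $q$ would give decreasing iterates that eventually become negative. So all weights lie in $[q,q^{-1}]$, and hence in $\{q,q^{-1}\}$. Cycles have even length because $\Gamma$ is bipartite. Q.E.D.

**Theorem 5.2.** *Let $n\ge3$, and let $A_u(Q)$ act ergodically on a von Neumann algebra $M$. Then $M$ is injective if and only if the action is Morita equivalent to one of the following:*

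(a) *the trivial action on $\mathbb C$;*

(b) *a product action;*

(c) *a Cuntz action;*

(d) *the boundary action on $B_k$, for some $k\ge0$.*

*For $n=2$ the same holds, with (d) replaced by the ergodic actions of the projective version $SO_q(3)$ of $A_u(Q)$.*

*Proof.* The listed algebras are injective by §3, and injectivity is a Morita invariant. Conversely, assume that $M$ is injective. By Lemma 2.2(2), each $y\in J$ has at most one vertex $(y,\epsilon)$ that is not a tip.

Suppose that this vertex exists and lies on a half-line, at distance $k\ge1$ from the tip $(x,\epsilon')$. We then call $\pi(y)=x$ the *parent* of $y$. We let $\beta(y)$ be the alternating word of length $k$ ending in $\epsilon'$. By Lemma 2.2(3), $\beta(y)x=y$. So the unit vector $T^y\in K_{\beta(y)}(y,x)$, which is unique up to a phase, satisfies
$$\sum_iT^y_iT_i^{y*}=p_y,\qquad T_i^{y*}T_j^{y'}=\delta_{yy'}\delta_{ij}\,p_{\pi(y)}. \tag{5.1}$$
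Points without a parent are called *roots*. An edge outside the half-lines joins two roots.

Consider the edge $e$ from $(x_k,\epsilon_k)$ to $(x_{k+1},\epsilon_{k+1})$ on a half-line. If $k=0$, then $S^e$ is a multiple of $T^{x_1}$. If $k\ge1$, then
$$S^e_i=\sum_j(S_i^eT_j^{x_k})T_j^{x_k*}.$$
The elements in parentheses form a $(v_{k+1}\oplus v_{k-1})$-multiplet in $p_{x_{k+1}}Lp_{x_0}$. They therefore lie in the span of the $T_l^{x_{k+1}}$.

Hence $L_0$ is generated by the $T^y$, their adjoints, and the $S^e$ with $e$ outside the half-lines. For such $e$ we have $S^e_iT^y_j=0$ and $T_j^{y*}S_i^e=0$, since $y$ is not a root. Together with (5.1), this shows that $L_0$ is spanned by the $p_x$ and the monomials of the form
$$T\cdots T\;S\cdots S\;T^*\cdots T^* . \tag{5.2}$$

*Suppose that there is a root $x$.* A monomial (5.2) in $M_x$ contains no $T$ and no $T^*$. Each root has at most one vertex outside the half-lines, so its factors $S$ follow a closed path in $\Gamma$. If both vertices of $x$ are tips, then $M_x=\mathbb C$. Otherwise $M_x=M_x^\epsilon$, where the component of $(x,\epsilon)$ is not a half-line. Replacing $x$ by a neighbouring root if necessary, we may take $\epsilon=u$.

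If $n=2$, this says that the action factors through the projective version. If $n\ge3$, the component is a line or a cycle of length $2k$, by Lemma 5.1. We put $k=0$ in the case of a line. The component covers the graph of $\mathcal E$. Its closed paths at $(x,u)$ correspond to the closed paths downstairs whose degree is a multiple of $2k$.

By Lemma 2.2(1), the resulting correspondence of monomials preserves the invariant states. These are faithful, so it extends to an equivariant isomorphism $M_x\cong B_k$.

*Suppose that there is no root.* Fix $x\in J$, and now put $x_j=\pi^j(x)$ and $\beta_j=\beta(x_{j-1})$. Let $\epsilon$ be the letter for which $(x_j,\epsilon)$ is a tip. Then $\epsilon$ is both the last letter of $\beta_j$ and the first letter of $\beta_{j+1}$. So the $\beta_j$ are the blocks of an infinite word. By (5.2), $M_x$ is the weakly closed span of the entries of
$$T^{x_0}\cdots T^{x_{j-1}}\,(T^{x_0}\cdots T^{x_{l-1}})^*,\qquad x_j=x_l .$$

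If the $x_j$ are distinct, then $j=l$. These entries are the matrix units of an increasing sequence of algebras $B(H_{\beta_1\cdots\beta_j})$, each with its adjoint action. This is case (b).

Otherwise, after replacing $x$ by an ancestor, the sequence $(x_j)$ has a least period $m$, and $j\equiv l\pmod m$. By (5.1), both products can be completed to a whole number of periods. So $M_x$ is generated by the entries of $T^{x_0}\cdots T^{x_{m-1}}$. They form a multiplet of Cuntz isometries for the word $\beta_1\cdots\beta_m$, whose first and last letters agree. This is case (c).

In both cases, uniqueness of the invariant state identifies the weak closures. Q.E.D.

**Theorem 5.3.** *Let $n\ge3$. The injective von Neumann algebras that admit an ergodic action of $A_u(Q)$ are exactly the following factors:*

(1) *$B(H_v)$, where $v$ is any word;*

(2) *$R(Q,q^{2k})$, where $k\ge0$;*

(3) *$R(Q,r_1^{\deg v}d_v)$, where $v$ is a non-empty word whose first and last letters agree.*

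*Proof.* The actions Morita equivalent to the trivial one are the adjoint actions on the $B(H_v)$. Every non-zero corner of a matrix algebra over $R$, $R_\lambda$ or $R_\infty$ is isomorphic to that factor. Now apply Theorems 5.2 and 3.1. Q.E.D.

**Corollary 5.4.** *Let $n\ge3$. Then $A_u(Q)$ acts ergodically on $R$ if and only if $Q$ is scalar. If $\Lambda_Q$ is dense, then $R_\infty$ is the only infinite dimensional injective von Neumann algebra on which $A_u(Q)$ acts ergodically.*

**Corollary 5.5.** *Let $n\ge3$ and $q+q^{-1}=n$. Then $A_u(n)$ has no ergodic action on $R_\infty$. It has one on $R_\lambda$ if and only if either $\lambda=q^{2k}$ with $k\ge1$, or $\lambda^{-1}=d_{k_1}\cdots d_{k_m}$ with $m\ge1$, all $k_j\ge1$, and an even number of the $k_j$ even.*

Indeed, a word with blocks of lengths $k_1,\dots,k_m$ has equal first and last letters exactly when $\sum(k_j-1)$ is even. For example, $A_u(3)$ acts ergodically on $R_{1/3}$ and $R_{1/21}$, but not on $R_{1/2}$ or $R_{1/8}$.

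*Remark.* Two product actions are Morita equivalent if and only if their words have a common tail.

Deleting the first block preserves the Morita class, which gives one direction. For the other, let $x_j\in J$ be obtained by deleting $j$ blocks, and let $\epsilon$ be the first letter of $\beta_{j+1}$. Amplifying $M_{x_j}$ by an alternating word ending in $\epsilon$ gives another product action, which is ergodic. So $(x_j,\epsilon)$ is a tip, $\pi(x_{j-1})=x_j$, and $\beta(x_{j-1})=\beta_j$. Points joined by an edge on a half-line have a common ancestor, and any two points of $J$ are joined by a chain of edges. The common tail follows.

Thus, for $n\ge3$, Wang's product action is one of continuum many pairwise inequivalent ergodic actions on the same factor.

## 6. Ergodic actions on non-injective factors

In this section we remove injectivity from the statement about type $\mathrm{III}_0$. The method is that of Vergnioux [Ve] and Vaes–Vergnioux [VV], applied to the algebra $L$.

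Recall that $M\subset B(H)$ has *property (AO)* if there are weakly dense unital $C^*$-algebras $\mathcal A\subset M$ and $\mathcal B\subset M'$, with $\mathcal A$ locally reflexive, such that the product map $\mathcal A\odot\mathcal B\to B(H)/K(H)$ is continuous for the minimal norm. A non-injective factor with separable predual and property (AO) is full ([HR], Theorem A and §3).

**Theorem 6.1.** *Let $n\ge3$. Every von Neumann algebra with an ergodic action of $A_u(Q)$ has property (AO).*

*Proof.* Let $\mathcal A$ be the norm closure of $p_oL_0p_o$. Its crossed product by $A_u(Q)$ is a direct sum of algebras of compact operators [Bo]. By duality [BS], $\mathcal A$ is stably isomorphic to the reduced crossed product of this sum by the dual of $A_u(Q)$. That dual is exact ([VV], §6). So $\mathcal A$ is exact, and hence locally reflexive.

Write $\mathcal H=L^2(L,\varphi)=\bigoplus_v\mathcal H_v$ according to spectral subspaces. Choose bases in which the $Q_v$ are diagonal. Give $K_v=\bigoplus_{x,y}K_v(y,x)$ the inner product defined by $\sum_i(Q_v^{-1})_{ii}T_i^*S_i\in\mathbb Cp_x$. Then $v\mapsto K_v$ is a contravariant unitary tensor functor to Hilbert spaces graded by $J\times J$. The map $S\otimes e_i\mapsto d_v^{1/2}S_i$ identifies $K_v\otimes H_v$ with $\mathcal H_v$.

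In this way $\mathcal H_{vv'}$ becomes a subspace of $\mathcal H_v\otimes_J\mathcal H_{v'}$. The projection $\Pi_{vv'}$ onto it is the tensor product of the projection onto $H_{vv'}$ with its image under the functor. The $vv'$-component of a product $\xi\eta$ is
$$c_{v,v'}\Pi_{vv'}(\xi\otimes\eta),\qquad c_{v,v'}=(d_vd_{v'}/d_{vv'})^{1/2}.$$

For every letter $\epsilon$ we have, uniformly in $v'$,
$$\|(\Pi_{\epsilon v}\otimes1)(1\otimes\Pi_{vv'})-\Pi_{\epsilon vv'}\|=O(q^{|v|}),\qquad|c_{\epsilon,vv'}-c_{\epsilon,v}|=O(q^{|v|}). \tag{6.1}$$
Both differences vanish unless $\epsilon v$ is alternating. In that case, the first bound is the estimate for Jones–Wenzl projections in the appendix of [VV], applied to each of the two tensor factors. The second follows from the formula for $d_k$.

Define an isometry $V:\mathcal H\to\mathcal H\otimes\mathcal H$ as follows. For $\xi\in\mathcal H_v$ with $|v|=m$, let $V\xi$ be $(m+1)^{-1/2}$ times the sum of the copies of $\xi$ in the spaces $\mathcal H_{v'}\otimes_J\mathcal H_{v''}$, over all cuts $v=v'v''$.

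Left multiplication by a generator $S=S^e_i\in\mathcal H_\epsilon$ equals $\ell(S)+\ell(S^*)^*$, where
$$\ell(S)\xi=c_{\epsilon,v}\Pi_{\epsilon v}(S\otimes\xi),\qquad\xi\in\mathcal H_v .$$
By (6.1), applying $\ell(S)$ before or after cutting at $v=v'v''$ gives results that differ by $O(q^{|v'|})\|\xi\|$. The same holds for $\ell(S^*)^*$, where only the constants $c$ differ. Distinct cuts are orthogonal. So $(S\otimes1)V-VS$ has norm $O(m^{-1/2})$ on the vectors of length $m$.

By (2.3), right multiplication by $S$ is bounded, and its adjoint is a multiple of right multiplication by $S^*$. The same estimate therefore holds on the right, with the second tensor factor.

Let $a$ and $b$ be a left and a right multiplication by elements of $p_oL_0p_o$. They change lengths by bounded amounts, and $L^2(M)$ is finite dimensional in each length. Hence $V^*(a\otimes b)V-ab$ is compact on $L^2(M)$. Taking for $\mathcal B$ the norm closure of the right multiplications gives property (AO). Q.E.D.

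**Corollary 6.2.** *Let $n\ge3$. A factor with an ergodic action of $A_u(Q)$ either appears in Theorem 5.3, or is non-injective and full. In particular, $A_u(Q)$ has no ergodic action on any factor of type $\mathrm{III}_0$.*

*Proof.* The predual is separable, since there are countably many spectral subspaces and each is finite dimensional. The first statement follows from Theorems 5.3 and 6.1. No factor in Theorem 5.3 has type $\mathrm{III}_0$, and no factor of type $\mathrm{III}_0$ is full [C2]. Q.E.D.

In the injective case, factoriality is a conclusion of Theorem 5.3. In Corollary 6.2 it is a hypothesis, which we have not been able to remove.

**Problem.** For $n\ge3$, is every von Neumann algebra with an ergodic action of $A_u(Q)$ a factor?
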